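\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{corr}{Corollary}[section]
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\psh}{\mathrm{PSH}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{A universal diameter bound for the K\"ahler--Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the diameter along the normalized K\"ahler--Ricci flow on an arbitrary compact K\"ahler manifold, on the whole maximal time interval, in terms of the dimension, the initial diameter $D$ and a lower bound $-K$ for the initial Ricci curvature. The bound does not depend on the manifold and is exponential in $\sqrt K D$. Exponential growth does occur in every dimension $n\ge2$, even when the canonical bundle is ample. As a corollary, the flow on a smooth minimal model of general type converges to the canonical model at a Gromov--Hausdorff rate which is also independent of the manifold.
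\end{abstract}
\maketitle

\section{Introduction}

The analytic minimal model program of Song and Tian \cite{ST} predicts the Gromov--Hausdorff limits of the K\"ahler--Ricci flow, and the first estimate it calls for is a bound on the diameter. Let $(X,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$, and let $\omega(t)$, $0\le t<T\le\infty$, be the maximal solution of
\begin{equation}\label{KRF}
\frac{\partial\omega}{\partial t}=-\ric(\omega)-\omega,\qquad \omega(0)=\omega_0 .
\end{equation}
By \cite{TZ1}, $T=\infty$ exactly when $K_X$ is nef.

Guo \cite{G} proved that the diameter stays bounded if $X$ is projective, $K_X$ is big and nef, and $\ric(\omega(t))\ge-K\omega(t)$ for all $t\ge0$. The curvature hypothesis was removed by Guo--Song--Weinkove \cite{GSW} for surfaces, by Tian--Zhang \cite{TZ2} for $n\le3$, and by Wang \cite{W} for all $n$. The bound was extended to semi-ample $K_X$ by Jian--Song \cite{JS1}, and to nef $K_X$ by Guo--Phong--Song--Sturm \cite{GPSS1,GPSS2}, Guedj--T\^o \cite{GT} and Vu \cite{V}. For $T<\infty$ it was proved in \cite{GPSS1} when the volume does not collapse. Jian--Song \cite{JS2} recently obtained it for all finite time singularities, from their Type I scalar curvature estimate and the transcendental base point free theorem.

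In these results the constant depends on $(X,\omega_0)$, through an $\alpha$-invariant, a pluricanonical map or a contraction. We show that Guo's curvature bound, imposed only at $t=0$, where it holds for some $K$ by compactness, gives a constant that does not depend on the manifold.

\begin{theorem}\label{thm:1}
There is a constant $C=C(n)$ with the following property. Let $(X,\omega_0)$ be any compact K\"ahler manifold of dimension $n$, and let $K\ge0$ and $D>0$ satisfy
$$\ric(\omega_0)\ge-K\omega_0,\qquad \diam(X,\omega_0)\le D .$$
Then along \eqref{KRF}, for all $t\in[0,T)$,
\begin{equation}\label{eqn:main}
\diam(X,\omega(t))\le D_t:=e^{C(1+\sqrt KD)}\big(1+De^{-t/2}\big).
\end{equation}
Moreover, for every $q>2n$ there is $c=c(n,q)>0$ such that
\begin{equation}\label{eqn:vol}
\frac{\mathrm{Vol}_{\omega(t)}(B_{\omega(t)}(x,r))}{\mathrm{Vol}_{\omega(t)}(X)}\ge c\Big(\frac r{D_t}\Big)^q,\qquad x\in X,\quad 0<r\le D_t .
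\end{equation}
If $K_X$ is nef, both estimates hold with $D_t=e^{C(1+\sqrt KD)}D(\sqrt K+e^{-t/2})$.
\end{theorem}

\begin{remark}
No lower bound on the initial volume is assumed, and the flow may collapse at a finite time $T$. By \eqref{eqn:vol}, the time slices of all flows with given $n,K,D$ form a Gromov--Hausdorff precompact family. The proof uses neither a base point free theorem nor an upper bound for the scalar curvature, so it also gives a different proof of the global diameter bound in \cite{JS2}.
\end{remark}

When $K_X$ is big and nef, the flow converges in the Gromov--Hausdorff sense to the canonical model $(X_{can},d_{KE})$, that is, to the metric completion of its singular K\"ahler--Einstein metric. This was proved in \cite{G} under the Ricci hypothesis and in \cite{W} without it, and Lee--Tosatti--Zhang \cite{LTZ} extended it to semi-ample $K_X$. Our estimates make the convergence uniform over all minimal models of general type.

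\begin{corr}\label{cor:1}
There are $C,c>0$, depending only on $n$, such that if $K_X$ is big and nef, $\ric(\omega_0)\ge-\omega_0$ and $\diam(X,\omega_0)\le D$, then
$$d_{GH}\big((X,\omega(t)),(X_{can},d_{KE})\big)\le e^{C(1+D)-ct},\qquad t\ge0 .$$
\end{corr}

If $n=1$ and $\ric(\omega_0)\ge-\omega_0$, then $\omega(t)\le\omega_0$ and the diameter never increases. One might therefore expect a bound linear in $D$ in all dimensions. This is false, and the exponential in Theorem \ref{thm:1} is optimal up to the value of $C(n)$.

\begin{theorem}\label{thm:2}
Let $n\ge2$. There is $c=c(n)>0$ such that for every sufficiently large $D$ there is a projective $n$-fold $X$ with $K_X$ ample, carrying a K\"ahler metric $\omega_0$ with
$$|Rm(\omega_0)|\le1,\qquad \ric(\omega_0)\ge-\omega_0,\qquad \diam(X,\omega_0)\le D,$$
for which $\lim_{t\to\infty}\diam(X,\omega(t))\ge e^{cD}$.
\end{theorem}

The main step is Proposition \ref{prop:flow}. It says that the flow propagates the exponential integrability of $\omega(t)$-plurisubharmonic functions with respect to the normalized volume form of $\omega(t)$ itself. Near a collapsing singularity we have no bound for the density of this volume form, so the criterion of \cite{GPSS1} cannot be applied directly. We prove instead a Bernstein--Markov inequality for $\omega(t)$ with respect to the volume form at an earlier time, and pass to time $t$ by the comparison principle. The metrics in Theorem \ref{thm:2} are built in Section \ref{sec:ex}. The integrability estimate needed at $t=0$ is proved in the Appendix.

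Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$, whose values may change. Distances and gradients refer to the Riemannian metric $\omega(\cdot,J\cdot)$, and $\Delta=\tr_\omega\ddbar$ is half of its Laplacian. We write $\mu_\omega=\omega^n/\int_X\omega^n$.

\section{Preliminaries}

We use the following quantitative form of Tian's $\alpha$-invariant \cite{Ti}. Standard facts from pluripotential theory can be found in \cite{GZ1}.

\begin{defn}
Let $\theta$ be a smooth closed real $(1,1)$-form in a K\"ahler class, and let $\nu$ be a smooth volume form of mass one. We denote by $M(\theta,\nu)$ the infimum of all $M>0$ such that
$$\int_Xe^{(\sup w-w)/M}d\nu\le2\qquad\text{for all }w\in\psh(X,\theta).$$
For a K\"ahler metric $\omega$ we put $M(\omega)=M(\omega,\mu_\omega)$.
\end{defn}

This quantity is increasing and homogeneous of degree one in $\theta$. Since every $w$ is a decreasing limit of smooth $\theta$-psh functions, it is enough to test smooth $w$.

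\begin{lemma}\label{lem:tail}
\begin{enumerate}[label=(\roman*)]
\item If $M(\theta,\nu)\le M$, then every $w\in\psh(X,\theta)$ satisfies $\sup w\le\int w\,d\nu+M$ and $\nu\{w<\sup w-k\}\le2e^{-k/M}$ for $k\ge0$.
\item Let $B\ge0$. If $\nu\{w<\sup w-k\}\le e^{B-k/M}$ for all $k\ge0$ and all smooth $w\in\psh(X,\theta)$, then $M(\theta,\nu)\le4M(1+B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (i) follows from the inequalities of Jensen and Chebyshev. In (ii), integrating the tail bound gives $\int e^{(\sup w-w)/(2M)}d\nu\le1+e^B\le e^{1+B}$. Now apply Jensen's inequality with the exponent $1/(2+2B)$.
\end{proof}

We need Ko\l odziej's estimate \cite{Ko} with the dependence of the constants given by Di Nezza--Guedj--Guenancia. The statement below is \cite[Theorem A and \S1.4]{DGG}, applied to $\theta/M$.

\begin{theorem}\label{thm:K}
Suppose $M(\theta,\nu)\le M$. Let $\theta+\ddbar\rho$ be a K\"ahler metric whose normalized volume form is $g\nu$, where $\|g\|_{L^p(\nu)}\le2$ for some $p>1$. Then
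$$w-\sup w\le\rho-\sup\rho+C(n,p)M\qquad\text{for all }w\in\psh(X,\theta).$$
In particular, if $\theta\ge0$ then $\mathrm{osc}\,\rho\le C(n,p)M$.
\end{theorem}

The next lemma is a version of the estimates of \cite{GPSS1,GPSS3}, from which the idea of using an auxiliary Monge--Amp\`ere equation is taken. We include a proof in order to follow the constants.

\begin{lemma}\label{lem:sob}
Suppose $M(\omega)\le M$ and $q>2n$. Then all Lipschitz functions $f$ satisfy
\begin{equation}\label{eqn:sob}
\|f\|^2_{L^{2q/(q-2)}(\mu_\omega)}\le C(n,q)\int_X(M|\nabla f|^2+f^2)\,d\mu_\omega .
\end{equation}
Furthermore $\mu_\omega(B(x,r))\ge c(n,q)(r/\sqrt M)^q$ for $r\le\sqrt M$, and $\diam(X,\omega)\le C\sqrt M$.
\end{lemma}
\begin{proof}
We rescale so that $M=1$ and write $\mu=\mu_\omega$. Let $h>0$ be smooth with $\|h\|_{L^{q/2}(\mu)}\le1$. By Yau's theorem \cite{Y} we can solve
$$(\omega+\ddbar\psi)^n=\Big(h^n+1-\int h^nd\mu\Big)\omega^n,\qquad\sup\psi=0 .$$
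Theorem \ref{thm:K} with $p=q/(2n)$ shows that $U=1-\psi$ satisfies $1\le U\le C(n,q)$. The arithmetic-geometric mean inequality gives $-\Delta U\ge n(h-1)$. Integrating by parts,
$$n\int\frac{h-1}Uf^2d\mu\le\int\frac{-\Delta U}{U}f^2d\mu\le\frac12\int|\nabla f|^2d\mu .$$
Hence $\int hf^2d\mu\le C(n,q)\int(|\nabla f|^2+f^2)d\mu$, and taking the supremum over $h$ gives \eqref{eqn:sob}.

For $r\le1$, the function $f=(r-d(x,\cdot))_+$ gives
$$\mu(B(x,r))\ge c(n,q)\,r^2\mu(B(x,r/2))^{1-2/q}.$$
We iterate this. Since $\omega$ is smooth, $\mu(B(x,2^{-j}r))^{(1-2/q)^j}\to1$, and we obtain $\mu(B(x,r))\ge c(n,q)r^q$. With $q=4n$ this bounds the number of disjoint unit balls, and hence the diameter.
\end{proof}

For the initial metric we use the following estimate, whose proof is in the Appendix.

\begin{lemma}\label{lem:init}
If $\ric(\omega)\ge-K\omega$ with $K\ge0$, and $\diam(X,\omega)\le D$, then $M(\omega)\le D^2e^{C(1+\sqrt KD)}$.
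\end{lemma}

\section{Estimates along the flow}

This section is devoted to the following estimate.

\begin{prop}\label{prop:flow}
Suppose $\ric(\omega_0)\ge-\omega_0$ and $M(\omega_0)\le M$. Then
$$M(\omega(t))\le C(1+M)^4\qquad\text{for all }t\in[0,T).$$
If $T=\infty$, then $M(\omega(t))\le CM(1+M)$.
\end{prop}

The scalar curvature $R=\tr_\omega\ric(\omega)$ satisfies
$$(\partial_t-\Delta)(R+n)=|\ric+\omega|^2-(R+n),$$
so $R\ge-n$ is preserved. As $\partial_t\log\omega^n=-R-n$, the volume form $\omega(t)^n$ is pointwise nonincreasing in $t$.

Fix $t\in[0,T)$. To treat small and large $t$ together, we pass to the unnormalized flow and extend it backwards by scaling. For $0<s\le1$ put
$$\tilde\omega_s=s\,\omega\big((t+\log s)_+\big),\qquad u_s=\log\frac{\tilde\omega_s^n}{(s\omega_0)^n},\qquad\varphi_s=\int_0^su_\sigma\,d\sigma,$$
$$\theta_s=s\omega_0-(s-e^{-t})_+\big(\ric(\omega_0)+\omega_0\big).$$
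Thus $\tilde\omega_1=\omega(t)$. For $s\le e^{-t}$ we have $u_s=0$, and for $s>e^{-t}$ we have $\partial_s\tilde\omega_s=-\ric(\omega_0)+\ddbar u_s$. Therefore $\tilde\omega_s=\theta_s+\ddbar\varphi_s$, the function $\varphi_s$ is $C^1$ in $s$, and
\begin{equation}\label{eqn:MA}
\frac{\partial\varphi_s}{\partial s}=\log\frac{(\theta_s+\ddbar\varphi_s)^n}{(s\omega_0)^n}.
\end{equation}
Both $\theta_s$ and $\varphi_s$ are concave in $s$, the latter because $u_s$ is nonincreasing. Also $\theta_s\le\omega_0$. We write
$$\mu=\mu_{\omega_0},\qquad\nu=\mu_{\tilde\omega_{1/2}} .$$

\begin{lemma}\label{lem:half}
We have $M(\theta_s,\nu)\le CM(1+M)$ for all $s\in(0,1]$, and $M(\tilde\omega_{1/2})\le CM(1+M)$.
\end{lemma}
\begin{proof}
Let $v_s=\int\tilde\omega_s^n/\int\omega_0^n$. For $0<s<1$, concavity gives $\theta_{1/2}-\frac12\theta_s\ge\frac12\theta_{1-s}$. So the class $[\theta_{1/2}]-\frac12[\theta_s]$ is K\"ahler, and $v_s\le2^nv_{1/2}$. By Jensen's inequality, $\int u_sd\mu\le\log v_{1/2}+n\log(2/s)$. Since $u_s$ is nonincreasing and $\varphi_{1/2}$ is $\omega_0$-psh, Lemma \ref{lem:tail}(i) gives
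$$u_{1/2}\le2\varphi_{1/2}\le2M+2\int\varphi_{1/2}\,d\mu\le2M+\log v_{1/2}+C .$$
Hence $\nu\le e^{2M+C}\mu$. As $M(\theta_s,\mu)\le M$, the first claim follows from Lemma \ref{lem:tail}.

Call this first bound $M'$. Let $\phi\in\psh(X,\tilde\omega_{1/2})$ with $\sup\phi=0$, and put $w=\varphi_{1/2}+\phi$. Theorem \ref{thm:K}, with $\theta=\theta_{1/2}$, $\rho=\varphi_{1/2}$ and $g=1$, gives $\sup w\ge\sup\varphi_{1/2}-CM'$. Therefore $\phi\ge w-\sup w-CM'$ and $\nu\{\phi<-k\}\le e^{C-k/M'}$. We conclude by Lemma \ref{lem:tail}(ii).
\end{proof}

The next lemma is the Bernstein--Markov inequality. Its constant does not involve the volume of $\tilde\omega_1$, which may be arbitrarily small compared with that of $\tilde\omega_{1/2}$. Subsolutions built from an elliptic equation in a similar way appear in \cite{GZ2}.

\begin{lemma}\label{lem:BM}
For every $f\in\psh(X,\tilde\omega_1)$ and every $p\ge4$,
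$$\sup_Xe^{pf}\le e^{C(1+M)^2}p^{2n}\int_Xe^{pf}d\nu .$$
\end{lemma}
\begin{proof}
We may assume that $f$ is smooth and $\int e^{pf}d\nu=1$. Put $\delta=2/p\le\frac12$ and solve
$$(\tilde\omega_{1/2}+\ddbar\psi)^n=Z^{-1}(1+e^{f/\delta})\,\tilde\omega_{1/2}^n,\qquad\sup\psi=0,$$
where $Z\in[1,2]$ is the normalizing constant. The density has norm at most $2$ in $L^2(\nu)$. By Lemma \ref{lem:half} and Theorem \ref{thm:K}, we have $\psi\ge-S$ with $S=C(1+M)^2$.

For $s\in[1-\delta,1]$ let
$$\lambda=2(1-s),\qquad\kappa=1-\frac{1-s}\delta,\qquad b(s)=\int_{1-\delta}^s\big(2S+1-n\log(1-\sigma)\big)d\sigma,$$
and consider
$$\Phi_s=\lambda(\varphi_{1/2}+\psi)+(1-\lambda)\varphi_1+\kappa f-b(s).$$
We have $0\le\kappa\le1-\lambda$ and $\theta_s\ge\lambda\theta_{1/2}+(1-\lambda)\theta_1$. Hence $\theta_s+\ddbar\Phi_s\ge\lambda(\tilde\omega_{1/2}+\ddbar\psi)$, and for $s<1$,
$$\log\frac{(\theta_s+\ddbar\Phi_s)^n}{(s\omega_0)^n}\ge n\log(1-s)+u_{1/2}+\frac f\delta-\log2 .$$
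On the other hand $2(\varphi_1-\varphi_{1/2})\le u_{1/2}$, so
$$\frac{\partial\Phi_s}{\partial s}=2(\varphi_1-\varphi_{1/2})-2\psi+\frac f\delta-b'(s)\le n\log(1-s)+u_{1/2}+\frac f\delta-1 .$$
Thus $\Phi_s$ is a strict subsolution of \eqref{eqn:MA}. At $s=1-\delta$ we have $\kappa=b=0$, and concavity gives $\Phi_s\le\lambda\varphi_{1/2}+(1-\lambda)\varphi_1\le\varphi_s$. By the maximum principle, $\Phi_s\le\varphi_s$ for $1-\delta\le s<1$. Letting $s\to1$ we get
$$f\le b(1)=\delta\big(2S+1+n+n\log(1/\delta)\big).$$
Multiplying by $p=2/\delta$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
If $T=\infty$, we carry out the construction above with $t+\log2$ in place of $t$. Then $\tilde\omega_{1/2}=\frac12\omega(t)$, and Lemma \ref{lem:half} gives the second assertion.

For the first assertion write $\omega=\tilde\omega_1=\omega(t)$. Fix $N=C(1+M)^2\ge1$ such that $M(\theta_1,\nu)\le N$ and
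\begin{equation}\label{eqn:BM}
\sup e^{pf}\le e^Np^{2n}\int e^{pf}d\nu,\qquad f\in\psh(X,\omega),\quad p\ge4 .
\end{equation}
Let $\phi\in\psh(X,\omega)$ be smooth with $\sup\phi=0$.

We first estimate the $\nu$-measure of the sublevel sets of $\phi$. By \eqref{eqn:BM} with $p=4$, we have $\int e^{4\phi}d\nu\ge e^{-C_1N}$ for some $C_1=C_1(n)\ge1$. Together with Lemma \ref{lem:tail}(i), this gives
$$\nu\{\phi\ge-C_1N\}\ge e^{-2C_1N}>\nu\{\varphi_1<\sup\varphi_1-3C_1N^2\}.$$
Some point therefore lies in the first set and not in the second. So the $\theta_1$-psh function $w=\varphi_1+\phi$ has $\sup w\ge\sup\varphi_1-4C_1N^2$, and hence $\phi\ge w-\sup w-4C_1N^2$. For a large $C_2=C_2(n)$, Lemma \ref{lem:tail}(i) now yields
\begin{equation}\label{eqn:nutail}
\nu\{\phi<-k\}\le e^{-k/(2N)},\qquad k\ge C_2N^2 .
\end{equation}

Next we replace $\nu$ by $\mu_\omega$. Fix such a $k$, let $\Omega=\{\phi<-k\}$, and let
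$$f=\big(\sup\{v\in\psh(X,\omega):v\le0\text{ on }X\setminus\Omega\}\big)^*$$
be the extremal function of $X\setminus\Omega$, a compact set with nonempty interior. By \cite[Chapter 9]{GZ1}, $f$ is a bounded nonnegative $\omega$-psh function, it vanishes almost everywhere on $X\setminus\Omega$, and $(\omega+\ddbar f)^n$ is supported in $X\setminus\Omega$. Take $p=e^{k/(8nN)}$. If $C_2$ is large, then $p\ge4$ and $2e^Np^{2n}\le e^{k/(2N)}$. By \eqref{eqn:BM} and \eqref{eqn:nutail},
$$e^{p\sup f}\le e^Np^{2n}\big(1+\nu(\Omega)e^{p\sup f}\big)\le\tfrac12e^{k/(2N)}+\tfrac12e^{p\sup f}.$$
Thus $\sup f<k/p$. The $\omega$-psh function $a=(1-\frac1p)f+\frac1p(\phi+k)$ consequently satisfies
$$\{\phi<-2k\}\subset\{a<0\}\subset\Omega .$$
Let $V=\int\omega^n$. The comparison principle and the inequality $(\omega+\ddbar a)^n\ge(1-\frac1p)^n(\omega+\ddbar f)^n$ give
$$\int_{\{a<0\}}\omega^n\le\int_{\{a<0\}}(\omega+\ddbar a)^n\le V-\int_{X\setminus\Omega}(\omega+\ddbar a)^n\le V-\Big(1-\frac1p\Big)^nV\le\frac{nV}p .$$
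We have shown that $\mu_\omega\{\phi<-2k\}\le ne^{-k/(8nN)}$ for $k\ge C_2N^2$. It follows that $\mu_\omega\{\phi<-k\}\le e^{CN-k/(16nN)}$ for all $k\ge0$. Lemma \ref{lem:tail}(ii) gives $M(\omega)\le CN^2$.
\end{proof}

\section{Metrics near an elliptic curve}\label{sec:ex}

We construct metrics of bounded curvature and small diameter on long cyclic covers of a fixed surface. The model is a complex hyperbolic cusp, in which a horizontal distance $L$ can be covered at a cost $O(\log L)$. We reproduce this shortcut in a neck around an elliptic curve, by a variation of the Calabi ansatz, while keeping the metric smooth across the curve. Constants in this section are independent of $L$.

Let $E=\mathbb C/\ell(\mathbb Z+i\mathbb Z)$, with coordinate $z$ and $x=\mathrm{Re}\,z$, and let $\mathcal L\to E$ have degree $2$. We choose $\ell$ so that $\theta=\ddbar(x^2/2)$ is the curvature form of a hermitian metric on $\mathcal L$. Take a basis $a_1,a_2$ of $H^0(E,\mathcal L)$ and general quartics $f_1,f_2$ on $\mathbb P^2$, and set
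$$Y=\{a_1f_2-a_2f_1=0\}\subset E\times\mathbb P^2 .$$
This is a general member of an ample base point free system, so it is a smooth connected surface. Its canonical bundle $(\mathcal L\boxtimes\mathcal O(1))|_Y$ is ample. Choose two of the sixteen points where $f_1=f_2=0$, say $P$ and $P'$, and let $\Sigma=E\times\{P\}$ and $\Sigma'=E\times\{P'\}$.

Using $(f_1,f_2)$ as coordinates near $P$, we identify a neighborhood of $\Sigma$ in $Y$ with a neighborhood of the zero section in $\mathcal L^{-1}\subset E\times\mathbb C^2$. Let $s$ be the logarithm of the squared norm on $\mathcal L^{-1}$, so that $\ddbar s=\theta$ away from $\Sigma$.

Near $P$ write $\omega_{FS}=\ddbar\rho$, where $\rho\ge0$ vanishes only at $P$. On $Y$ we replace $\rho$ by a regularized maximum of $\rho$ and $\epsilon(1+e^s)$, with $\epsilon$ small, and we do the same near $\Sigma'$. This gives a closed semipositive form $\gamma$, equal to $\epsilon\,\ddbar e^s$ near the two curves, such that $\theta+\gamma>0$. After multiplying $\gamma$ by a constant and adding a constant to $s$, we obtain a K\"ahler metric $\omega_Y$ with
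$$\omega_Y=\theta+\ddbar e^s$$
on two disjoint tubes $\{s<10\}$ around $\Sigma$ and $\Sigma'$.

For large $L\in\ell\mathbb N$, let $Y_L\to Y$ be the \'etale cover induced by $\mathbb C/(L\mathbb Z+i\ell\mathbb Z)\to E$. It is connected because the preimage of $\Sigma$ is connected, and $x$ defines a surjective map $Y_L\to\mathbb R/L\mathbb Z$.

\begin{prop}\label{prop:ex}
There are K\"ahler metrics $\omega_L$ on $Y_L$ with $|Rm(\omega_L)|\le C$ and $\diam(Y_L,\omega_L)\le C\log L$.
\end{prop}
\begin{proof}
{\it Step 1: definition of the metric.} Write $\jb r=(1+r^2)^{1/2}$. Fix a smooth $1$-periodic function $m:\mathbb R\to[0,1]$ which equals $1$ on $[0,\frac12]$ and $0$ on $[\frac58,\frac78]$. Put
$$h(x)=\kappa\jb{Lm(x/L)}^{-2},$$
where $\kappa\in[3,12]$ is chosen so that $h$ has mean value $3$. The function $Lm(x/L)$ is at most $L$, and its first two derivatives are $O(1)$ and $O(1/L)$. Hence
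\begin{equation}\label{eqn:h}
0<h\le12,\qquad|h'|\le Ch^{3/2},\qquad|h''|\le Ch^2,\qquad h\le12L^{-2}\text{ on }[0,L/2].
\end{equation}
Let $\beta(x)$ be the $L$-periodic function with $\beta''=h-3$ and $\beta(0)=0$. With $N=1000L^2$ we have $|\beta'|\le9L$ and $|\beta|\le N/100$. Define
$$r_0=s+3N,\qquad r_1=s+2N+\beta,\qquad r_2=s+N-\beta,\qquad r_3=s .$$

Let $\chi$ be an even cut-off function, equal to $1$ on $[-\frac23,\frac23]$ and supported in $[-\frac34,\frac34]$. Let $H$ be the convex function vanishing near $-\infty$ with
$$H''(r)=c_N\,\chi(r/N)\jb r^{-2},\qquad\int_{\mathbb R}H''=1 .$$
Then $c_N\to1/\pi$ as $N\to\infty$, and $H(r)=\max(r,0)$ for $|r|\ge3N/4$. Moreover
\begin{equation}\label{eqn:H}
\begin{aligned}
&|H^{(k)}(r)|\le C\jb r^{-k}&&\text{for }k=2,3,4\text{ and all }r,\\
&H''\ge c\jb r^{-2},\quad\min(H',1-H')\ge c\jb r^{-1}&&\text{for }|r|\le0.6N .
\end{aligned}
\end{equation}
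Choose smooth convex functions $F$ and $G$ with
\begin{align*}
F&=e^r/10+\text{const}\ \text{ for }r\le-1,&F&=H\ \text{ for }r\ge1,\\
G&=H\ \text{ for }r\le0,&G&=e^r-3r+\text{const}\ \text{ for }r\ge5 .
\end{align*}
The prescribed slopes increase by a definite amount across each transition interval. So we can arrange that on these intervals $F''$ and $G''$ are bounded below by $c$ and bounded in $C^2$, uniformly in $L$. On the lifted tube around $\Sigma$ we set
$$\omega_L=\theta+\ddbar\big(F(r_0)+H(r_1)+H(r_2)+G(r_3)\big).$$
Around $\Sigma'$ we do the same with $m(\cdot-\frac12)$ in place of $m$. Elsewhere $\omega_L$ is the pullback of $\omega_Y$.

For $s\ge0$ the first three terms add up to $3s+6N$. Hence $\omega_L=\omega_Y$ for $s\ge5$, and on $\{0\le s\le5\}$ it is a K\"ahler metric of bounded curvature, uniformly equivalent to $\omega_Y$. For $r_0\le1$ we have $\omega_L=\theta+\ddbar F(r_0)$, which extends to a K\"ahler metric across the zero section. After a dilation of the fibers, it is the pullback of a metric in a uniformly controlled family on a fixed disc bundle over $E$. So it has bounded curvature there, and the discs have bounded diameter.

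\smallskip
{\it Step 2: the curvature on the neck $\{1-3N\le s\le0\}$.} The function $y=s-x^2/2$ is pluriharmonic. Locally it is the real part of a function $w$ such that $(z,w)$ are holomorphic coordinates. Then $\omega_L=\ddbar U$, where
$$U(x,y)=\frac{x^2}2+\sum_{j=0}^3H(r_j)$$
depends only on the real parts of the coordinates. Up to constant factors, the metric is the real Hessian $D^2U$ and its curvature tensor is $-U_{ijkl}+U^{pq}U_{ikp}U_{jlq}$. It therefore suffices to show that $D^2U>0$, and that $D^3U$ and $D^4U$ are bounded in the norm defined by $D^2U$.

Put $p_j=H'(r_j)$, so that $1\ge p_0\ge p_1\ge p_2\ge p_3\ge0$. The Hessians of $r_0,r_1,r_2,r_3$ are $dx^2$, $(h-2)dx^2$, $(4-h)dx^2$ and $dx^2$. Thus
\begin{equation}\label{eqn:hess}
\begin{aligned}
D^2U&=B\,dx^2+\sum_{j}H''(r_j)\,dr_j^2,\\
B&=(p_1-p_2)h+(p_0-p_1)+(1-p_1)+4p_2+p_3 .
\end{aligned}
\end{equation}
At a given point of the neck let $j$ minimize $|r_j|$, and put $R=\jb{r_j}$. Then $|r_j|\le0.51N$, and $|r_i|\ge0.49N$ for $i\ne j$.

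All terms of $B$ are nonnegative. Since $(p_1-p_2)+(1-p_1)+p_2=1$, we have $B\ge h/12$. If $j\le1$, then $r_1\le|r_j|$, so $1-p_1\ge c/R$ by \eqref{eqn:H}. If $j\ge2$, then $r_2\ge-|r_j|$, so $p_2\ge c/R$. In either case
$$D^2U\ge c\,(h+R^{-1})\,dx^2+cR^{-2}dr_j^2>0 .$$
In the norm of $D^2U$ we thus have $|dx|^2\le C\min(R,1/h)$ and $|dr_j|\le CR$. Also $|dr_i-dr_j|\le2|\beta'||dx|\le CN$. Together with \eqref{eqn:h}, this gives for every $i$
$$|dr_i|+|D^2r_i|\le C\jb{r_i},\qquad|D^3r_i|+|D^4r_i|\le C .$$
For $k=3,4$, the tensor $D^k(H(r_i))$ is the sum of $H'(r_i)D^kr_i$ and of products of $H^{(l)}(r_i)$, $2\le l\le k$, with $l$ derivatives of $r_i$. All these terms are bounded, by \eqref{eqn:H}. Hence the curvature is bounded.

\smallskip
{\it Step 3: the diameter.} By Step 1 and \eqref{eqn:hess}, a radius of any disc fiber of either tube has length at most
$$C+C\sum_j\int_{-3N}^0\jb{r_j}^{-1}ds\le C\log L .$$
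In the tube around $\Sigma$, consider a path with $s=-3N/2$ and $0\le x\le L/2$, along which $\mathrm{Im}\,z$ and $\mathrm{Im}\,w$ are constant. On this path $p_0=1$, $p_3=0$, and $1-p_1$ and $p_2$ are $O(1/N)$. So $B\le CL^{-2}$ by \eqref{eqn:h}. The other terms of \eqref{eqn:hess} contribute at most $CN^{-2}|\beta'|^2dx^2\le CL^{-2}dx^2$. The path therefore has length at most $C$. The tube around $\Sigma'$ contains a similar path over $L/2\le x\le L$.

Let $W\subset Y$ be the complement of the two tubes $\{s<5\}$. It is a compact connected manifold with boundary. Its preimage in the infinite cyclic cover is connected, because the preimage of each boundary component is. By cocompactness, any two points of its preimage $W_L\subset Y_L$ with the same value of $x$ are joined in $W_L$ by a path of length at most $C$.

Starting from any point of $Y_L$, we reach $W_L$ along a radius. Without changing the value of $x$ at the endpoints, we then cross $W_L$ and descend along a radius to one of the two short paths. We follow that path to $x=0$ and return to $W_L$. Every point is thus within $C\log L$ of $W_L\cap\{x=0\}$, and this set has bounded diameter.
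\end{proof}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We write $\Lambda$ for any constant of the form $e^{C(1+\sqrt KD)}$. Let $A>0$ with $A\ge K$, and let $\hat\omega$ be the solution of \eqref{KRF} starting from $A\omega_0$. Both flows are rescalings of the same unnormalized flow, and
$$\omega(t)=\big(A^{-1}e^{-t}+1-e^{-t}\big)\hat\omega(t'),\qquad e^{t'}=1+A(e^t-1).$$
We have $\ric(A\omega_0)\ge-A\omega_0$, and $M(A\omega_0)\le AD^2\Lambda$ by Lemma \ref{lem:init}.

Take $A=\max(K,D^{-2})$, so that $1\le AD^2\le\Lambda$. Proposition \ref{prop:flow} gives $M(\hat\omega(t'))\le\Lambda$, and hence
\begin{equation}\label{eqn:Mt}
M(\omega(t))\le\Lambda(1+D^2e^{-t}).
\end{equation}
If $K_X$ is nef, we use the second assertion of Proposition \ref{prop:flow} and let $A$ decrease to $K$. This gives $M(\omega(t))\le\Lambda D^2(K+e^{-t})$. In both cases the theorem follows from Lemma \ref{lem:sob}.
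\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Now $\Lambda$ stands for constants of the form $e^{C(1+D)}$. Let $d_t$ be the distance of $\omega(t)$, and put $\mu_t=\mu_{\omega(t)}$ and $V_t=\int\omega(t)^n$. Since the limit is identified in \cite{W,LTZ}, it suffices to prove that
\begin{equation}\label{eqn:cauchy}
d_{GH}\big((X,d_a),(X,d_b)\big)\le\Lambda e^{-ct}\qquad\text{for all }a,b\ge t .
\end{equation}
By the diameter bound we may assume $t\ge C(1+D)$, with $C$ as large as we like.

The classes $[\omega(t)]$ decrease to $2\pi c_1(K_X)$. We have $V_0\le\Lambda$ by volume comparison, and $V_\infty\ge1$ because $K_X^n$ is a positive integer. Also $V_t-V_\infty\le ne^{-t}V_0$. So $V_{t-1}\le(1+\epsilon)V_\infty$ with $\epsilon=\Lambda e^{-t}<1$.

For $\sigma\ge t-1$ let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\omega(a)$ with respect to $\omega(\sigma)$, with sum $Q$ and product $P$. The monotonicity of the classes and of the volume forms gives
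$$\int Q\,d\mu_\sigma\le n(1+\epsilon),\qquad\int|P-1|\,d\mu_\sigma\le\epsilon .$$
In particular $\mu_a$ and $\mu_\sigma$ differ by at most $2\epsilon$ on every Borel set, and $\int(Q-nP^{1/n})d\mu_\sigma\le2n\epsilon$. The arithmetic-geometric mean inequality gives $(\sqrt{\lambda_n}-\sqrt{\lambda_1})^2\le Q-nP^{1/n}$. Since $\lambda_1\le P^{1/n}$, we obtain
\begin{equation}\label{eqn:eig}
\big\|(\sqrt{\lambda_n}-1)_+\big\|_{L^2(\mu_\sigma)}\le C\sqrt\epsilon .
\end{equation}

We claim that for every function $u$ which is $1$-Lipschitz for $d_a$, there is a function $u'$ such that
\begin{equation}\label{eqn:lip}
u'\text{ is }(1+\delta)\text{-Lipschitz for }d_b,\qquad\int|u-u'|\,d\mu_b\le\delta,\qquad\delta=\Lambda\epsilon^{1/(8n)} .
\end{equation}
By approximation we may take $u$ smooth. Let $\tau=\epsilon^{1/(4n)}$, and solve $\partial_\sigma v=\Delta_{\omega(\sigma)}v$ on $[b-\tau,b]$ with $v(b-\tau)=u$. Bochner's formula along the flow reads
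\begin{equation}\label{eqn:boch}
(\partial_\sigma-\Delta)|\nabla v|^2=|\nabla v|^2-|\nabla^2v|^2 .
\end{equation}
Hence $w=(e^{-(\sigma-b+\tau)/2}|\nabla v|-1)_+$ is a weak subsolution of the heat equation. As the volume form is nonincreasing,
$$\frac d{d\sigma}\int w^k\omega^n\le-c\int|\nabla w^{k/2}|^2\omega^n,\qquad k\ge2 .$$
By \eqref{eqn:Mt}, the Sobolev inequality \eqref{eqn:sob} holds at all times with $q=4n$ and $M=\Lambda$. Moser iteration and \eqref{eqn:eig} therefore give
$$\sup w(b)\le\Lambda\tau^{-n}\|w(b-\tau)\|_{L^2(\mu_{b-\tau})}\le\Lambda\epsilon^{1/4}.$$
Integrating \eqref{eqn:boch} also gives $\int_{b-\tau}^b\int|\partial_\sigma v|^2\omega(\sigma)^nd\sigma\le CV_b$. Since $\omega(b)^n\le\omega(\sigma)^n$, it follows that $\|v(b)-u\|_{L^2(\mu_b)}\le C\sqrt\tau$. So $u'=v(b)$ satisfies \eqref{eqn:lip}.

Let $r=\delta^{1/(8n+2)}$. By \eqref{eqn:vol}, every $r$-ball of $d_a$ or $d_b$ has normalized volume at least $\Lambda^{-1}r^{4n}$, and each of the two metrics has an $r$-net with at most $\Lambda r^{-4n}$ points. Apply \eqref{eqn:lip} to $u=d_a(x,\cdot)$ for each $x$ in the first net, and then with the roles of $a$ and $b$ exchanged. Let $G$ be the set on which $|u-u'|\le r$ for all these functions. Then
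$$\mu_a(X\setminus G)+\mu_b(X\setminus G)\le\Lambda r^{-4n-1}\delta=\Lambda r^{4n+1}.$$
For $t\ge C(1+D)$ this is smaller than the normalized volume of any $r$-ball, so $G$ is $r$-dense for both metrics. Given $y,z\in G$, choose $x$ in the first net with $d_a(x,y)\le r$. For $u=d_a(x,\cdot)$ we have
$$d_a(y,z)\le u(z)-u(y)+2r\le(1+\delta)d_b(y,z)+4r .$$
By symmetry and the diameter bound, $|d_a-d_b|\le4r+\Lambda\delta$ on $G\times G$. This proves \eqref{eqn:cauchy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $X$ be the product of $Y_L$ with $n-2$ copies of a fixed compact hyperbolic curve. Then $K_X$ is ample. Let $\omega_0$ be a fixed large multiple of the product of $\omega_L$ with the hyperbolic metrics. By Proposition \ref{prop:ex} it satisfies the required curvature bounds, and $\diam(X,\omega_0)\le C\log L$.

The flow converges smoothly to the K\"ahler--Einstein metric of $X$ \cite{Ca,TZ1}. By uniqueness this metric is a product, whose first factor is the pullback of the K\"ahler--Einstein metric of $Y$. The surjective map $x:X\to\mathbb R/L\mathbb Z$ is therefore Lipschitz for the limit metric, with a constant independent of $L$. Hence $\lim_{t\to\infty}\diam(X,\omega(t))\ge cL$. Given a large $D$, we take the largest $L\in\ell\mathbb N$ with $C\log L\le D$.
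\end{proof}

\section*{Appendix}

Here we prove Lemma \ref{lem:init} by a continuity argument. The equations we use are of the type studied by Berman \cite{B}. The comparison of distances through the trace and the segment inequality is an argument found in Guo--Song--Sturm \cite{GSS}, where it is carried out on a fixed manifold.

Rescale so that $D=1$, and put $A=K+2$. We fix $\Lambda=e^{C(1+\sqrt K)}$ such that every K\"ahler metric $\omega'$ on $X$ with $\ric(\omega')\ge-A\omega'$ and diameter at most $\sqrt n+4$ has the following properties, where $\mu'=\mu_{\omega'}$.
\begin{enumerate}[label=(\alph*)]
\item Every unit ball has $\mu'$-measure at least $\Lambda^{-1}$.
\item For continuous $F\ge0$, let $\mathcal F_F(x,y)$ be the infimum of $\int_\gamma F$ over minimizing geodesics $\gamma$ from $x$ to $y$. Then $\iint\mathcal F_F\,d\mu'd\mu'\le\Lambda\int F\,d\mu'$.
\item Every smooth $v\in\psh(X,\omega')$ satisfies $\sup v\le\int v\,d\mu'+\Lambda$.
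\end{enumerate}
Item (a) is the Bishop--Gromov inequality, and (b) is the segment inequality \cite[Theorem 2.11]{CC}. For (c), the estimates of Li--Yau \cite{LY1,LY2} and volume comparison bound the inverse of the first eigenvalue, and the heat kernel of $\mu'$ at time $1/A$, by $e^{C\sqrt A}$. So the Green function of $\mu'$ is at least $-e^{C\sqrt A}$, and (c) follows from $\Delta v\ge-n$.

Let $\phi\in\psh(X,\omega)$ be smooth with $\sup\phi=0$. For $\alpha\in[0,1]$, the Aubin--Yau theorem gives a unique K\"ahler metric $\omega_\alpha=\omega+\ddbar\psi_\alpha$ with
$$\omega_\alpha^n=e^{A\psi_\alpha-\alpha\phi}\omega^n .$$
It depends smoothly on $\alpha$, and $\psi_\alpha=0$ when $\alpha=0$. The maximum principle gives $\psi_\alpha\le0$, and
$$\ric(\omega_\alpha)=\ric(\omega)+A\omega+\alpha\ddbar\phi-A\omega_\alpha\ge-A\omega_\alpha .$$
Write $\mu=\mu_\omega$, $\mu_\alpha=\mu_{\omega_\alpha}$ and $\alpha_0=(16n^2\Lambda^7)^{-1}$.

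Suppose that $\alpha\le\alpha_0$ and $\diam(X,\omega_\alpha)\le\sqrt n+4$. The function $\phi-\psi_\alpha$ is $\omega_\alpha$-psh and has nonnegative supremum. So $\int(\psi_\alpha-\phi)d\mu_\alpha\le\Lambda$ by (c), and
\begin{equation}\tag{A.1}\label{eqn:ent}
0\le\int\log\frac{d\mu_\alpha}{d\mu}\,d\mu_\alpha\le(A-\alpha)\int\psi_\alpha\,d\mu_\alpha+\alpha\Lambda\le\alpha\Lambda .
\end{equation}
By Pinsker's inequality, $\mu$ and $\mu_\alpha$ differ on every Borel set by at most $\epsilon=\sqrt{\alpha_0\Lambda}=(4n\Lambda^3)^{-1}$. The trace $Q=\tr_\omega\omega_\alpha$ satisfies $\int Q\,d\mu=n$ and $Q\ge n\min(1,d\mu_\alpha/d\mu)$. Hence $F=(Q-n)_+$ has
$$\int F\,d\mu=\int(n-Q)_+\,d\mu\le n\epsilon .$$
Since $\omega_\alpha\le Q\omega$ and $\sqrt Q\le\sqrt n+F$, we have $d_{\omega_\alpha}(x,y)\le\sqrt n+\mathcal F_F(x,y)$, where $\mathcal F_F$ is computed with $\omega$.

Let $B_1,B_2$ be unit balls of $\omega_\alpha$ whose centers realize its diameter. By (a), $\mu(B_i)\ge(2\Lambda)^{-1}$. By (b), the average of $\mathcal F_F$ over $B_1\times B_2$ with respect to $\mu\times\mu$ is at most $4n\Lambda^3\epsilon=1$. Therefore $\diam(X,\omega_\alpha)\le\sqrt n+3$. This improves the assumed bound, so by continuity it holds for all $\alpha\in[0,\alpha_0]$.

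Finally take $\alpha=\alpha_0$. By \eqref{eqn:ent}, $\int(-\psi_\alpha)d\mu_\alpha\le\Lambda$. As $-\psi_\alpha$ is $\omega_\alpha$-psh, (c) gives $-\psi_\alpha\le2\Lambda$. Thus
$$\int e^{-\alpha_0\phi}d\mu=\int e^{-A\psi_\alpha}d\mu_\alpha\le e^{2A\Lambda}.$$
Lemma \ref{lem:tail}(ii) now gives $M(\omega)\le4(1+2A\Lambda)/\alpha_0\le e^{C(1+\sqrt K)}$. \qed

\end{document}
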